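\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathcal T}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Carleson measure estimates and rectifiability]{Carleson measure estimates and uniform rectifiability for second order parabolic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be an open set in space-time with interior corkscrews and Ahlfors regular boundary. Let $L=\partial_t-\di(A\nabla\cdot)$, where the mean oscillation of $A$ satisfies an $L^2$ Carleson condition of arbitrary size. We prove that bounded solutions satisfy a Carleson measure estimate if and only if $\partial\Omega$ is parabolic uniformly rectifiable. No capacity condition, connectivity or symmetry is assumed. The equivalence was known for the heat equation under a time-symmetric capacity density condition. We also show that solvability of the $L^p$ Dirichlet problem for such an operator forces uniform rectifiability. This answers a question that Bortz, Ferris, Hidalgo-Palencia and Hofmann raised for graph domains.
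\end{abstract}
\maketitle

\section{Introduction}

This paper determines the time-varying domains in which bounded solutions of $L=\partial_t-\di(A\nabla\cdot)$ satisfy a Carleson measure estimate, when the coefficients satisfy an $L^2$ Carleson condition. Dindo\v s, Petermichl and Pipher \cite{DPP}, extending the elliptic criterion of \cite{KKPT}, proved that in domains locally of Lewis--Murray type this estimate is equivalent to the $A_\infty$ property of parabolic measure. They then applied the criterion to coefficients of this kind. In their work the geometry of the domain is a hypothesis. We start from an open set with very little structure and show that the estimate holds exactly when the boundary is uniformly rectifiable in the parabolic sense.

For the heat equation the role of geometry is now well understood. Caloric measure above a $\mathrm{Lip}(1,1/2)$ graph can be singular \cite{KW}. It belongs to $A_\infty$ if the graph has half a time derivative in BMO \cite{LM}, and for graphs this condition is the same as parabolic uniform rectifiability \cite{HLN}. Bortz, Hofmann, Martell and Nystr\"om showed that uniform rectifiability is necessary for $L^p$ solvability, first for graphs \cite{BHMN1} and then for time-symmetrically Ahlfors regular boundaries \cite{BHMN2}. Uniform rectifiability implies the Carleson measure estimate for bounded caloric functions \cite{BHHLN2}. The converse, a parabolic version of \cite{GMT}, was recently proved by Bortz, Hidalgo-Palencia, Hofmann and Warta \cite{BHHW} under a time-symmetric capacity density condition. That is the result closest to ours.

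Less is known for variable coefficients. In \cite{BFHH} the necessity of the Lewis--Murray condition is proved for graphs under an $L^1$ Carleson condition on the derivatives of $A$. If $A$ is not symmetric, solvability is assumed there for both $L$ and $L^*$. The authors ask whether the $L^2$ condition suffices. In the elliptic setting the $L^2$ condition is treated in \cite{HMMTZ} for uniform domains, and the $L^1$ condition without connectivity in \cite{AGMT,CHM}.

We consider real measurable $n\times n$ matrices $A$, $n\ge2$, with
\begin{equation}\label{ell}
A\xi\cdot\xi\ge\lambda|\xi|^2,\qquad |A|\le\lambda^{-1}.
\end{equation}
Let $\Sigma=\partial\Omega$, let $\delta$ be the parabolic distance to $\Sigma$, and let $\osc(X)^2$ be the infimum, over constant matrices $A_0$, of the mean of $|A-A_0|^2$ on $B(X,\delta(X)/2)$. Our condition on the coefficients is
\begin{equation}\label{dkp}
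\int_{\Omega\cap B(Y,r)}\osc^2\,\delta^{-1}\,dX\le Cr^{n+1},\qquad Y\in\Sigma,\ 0<r<r_0.
\end{equation}
This is the parabolic form of the condition in \cite{DLM}. It is weaker than the gradient and oscillation conditions of \cite{DPP}. The estimate under study is
\begin{equation}\label{cme}
\int_{\Omega\cap B(Y,r)}|\nabla u|^2\delta\,dX\le Cr^{n+1},\qquad Y\in\Sigma,\ 0<r<r_0.
\end{equation}
We write $u_f$ for the solution with boundary data $f$. The remaining terms are defined in Section 2.

\begin{theorem}\label{T1}
Let $\Omega$ be as in Definition \ref{D:dom} with $r_0=\infty$, and let $A$ satisfy \eqref{ell} and \eqref{dkp}. The following are equivalent.
\begin{enumerate}
\item[(a)] Estimate \eqref{cme} holds uniformly for $u=u_f$, $f\in C_c(\Sigma)$, $|f|\le1$.
\item[(b)] Parabolic measure has a corona decomposition.
\item[(c)] $\Sigma$ is parabolic uniformly rectifiable.
\item[(d)] Estimate \eqref{cme} holds uniformly for all solutions in $\Omega$ with $|u|\le1$.
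\end{enumerate}
\end{theorem}

For the heat equation this removes the capacity hypothesis from \cite{BHHW}. The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are local, and we state them for any $r_0\le\infty$. The first needs no regularity of $A$. It takes the place of the criterion of \cite{DPP} when there is no connectivity.

\begin{theorem}\label{T2}
Let $\Omega$ be as in Definition \ref{D:dom} and let $A$ satisfy \eqref{ell}. If \textup{(a)} holds, or if the $L^p$ Dirichlet problem is solvable for some $p<\infty$, then parabolic measure has a corona decomposition.
\end{theorem}

\begin{theorem}\label{T3}
Let $\Omega$ be as in Definition \ref{D:dom} and let $A$ satisfy \eqref{ell} and \eqref{dkp}. If parabolic measure has a corona decomposition, then $\Sigma$ is parabolic uniformly rectifiable.
\end{theorem}

In particular, suppose the $L^p$ Dirichlet problem for such an $L$ is solvable above the graph of a $\mathrm{Lip}(1,1/2)$ function $\varphi$. Then $D_t^{1/2}\varphi\in\mathrm{BMO}$. This answers the question in \cite{BFHH}, with no assumption on $L^*$. In a general open set, $L^p$ solvability also requires some connectivity, and we do not characterize it.

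The main work is the proof of Theorem \ref{T3}. Under \eqref{dkp} the matrix may drift slowly, by large amounts, over infinitely many scales. A quantity that is insensitive to this drift is the flux $J=A\nabla v\cdot\nabla v/|\nabla v|$ of the Green function $v$. Since $J$ need not be convex in $\nabla v$, a single integration by parts does not give a square function estimate. We prove a dichotomy instead. Below a ball in which $v$ is nearly linear, either the boundary stays flat, with a square function bound, on a fixed proportion of the ball, or $J$ increases by a fixed amount on a fixed proportion. As $J$ is bounded, the second alternative can occur only boundedly many times.

Several ingredients are borrowed. The use of random signs in Section 4 is from \cite{GMT}; see also \cite{BHHW}. The blow-up at a touching point is Caffarelli's \cite{CS}, and the linearization follows De Silva \cite{DS}. The integrations by parts are in the tradition of \cite{KP}, and level sets of the Green function were used as coordinates in \cite{BHMN1}. We do not use the rectifiability theorems of \cite{BHMN1,BHMN2,BHHW}.

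\section{Preliminaries}

\subsection{The open sets}
Points are written $X=(x,t)\in\R^n\times\R$ and $Y=(y,t_Y)$. Balls and distances refer to $\|X\|=\max(|x|,|t|^{1/2})$, and $\nabla$ is the spatial gradient. Let $\sigma$ be the $(n+1)$-dimensional parabolic Hausdorff measure on $\Sigma$. A constant is \emph{structural} if it depends only on $n$ and on the constants in the hypotheses.

\begin{definition}\label{D:dom}
We assume that $\Omega$ is open and that there are $C_0$ and $r_0\in(0,\infty]$ such that, for all $Y\in\Sigma$ and $0<r<r_0$,
\[C_0^{-1}r^{n+1}\le\sigma(B(Y,r))\le C_0r^{n+1},\]
and $\Omega\cap B(Y,r)$ contains a ball of radius $r/C_0$.
\end{definition}

The part of $B(Y,r)$ in a time interval of length $\eps^2r^2$ is covered by $C\eps^{-n}$ balls of radius $\eps r$, so its $\sigma$-measure is at most $C\eps r^{n+1}$. Hence
\begin{equation}\label{time}
\Sigma\cap B(Y,r)\text{ contains two points whose times differ by at least }cr^2.
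\end{equation}

We use the usual dyadic cubes on $\Sigma$ (see \cite{Ch,BHHLN2}). They form nested Borel partitions, and the size $\ell(Q)$ halves from one generation to the next. Each cube has diameter at most $\ell(Q)$ and contains $\Sigma\cap B(Y_Q,a_0\ell(Q))$ for some $Y_Q\in Q$. The points of $Q$ within $\eps\ell(Q)$ of $\Sigma\setminus Q$ have measure at most $C\eps^{c}\sigma(Q)$. Let $\D(Q)$ be the family of subcubes of $Q$. A \emph{tree} with top $R$ is a subfamily of $\D(R)$ that contains, with each cube, all its ancestors in $\D(R)$.

\begin{definition}
Let $\beta(Y,r)^2=\inf_\Pi r^{-n-3}\int_{B(Y,r)}\dist(Z,\Pi)^2d\sigma(Z)$, where $\Pi$ runs over the hyperplanes parallel to the time axis. We call $\Sigma$ \emph{parabolic uniformly rectifiable} if
\[\int_0^r\int_{B(Y,r)}\beta(Z,\rho)^2\,d\sigma(Z)\frac{d\rho}\rho\le Cr^{n+1},\qquad Y\in\Sigma,\ 0<r<r_0.\]
\end{definition}

\subsection{Parabolic measure}
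Extend $A$ by the identity outside $\Omega$. The fundamental solution $\Gamma$ has two-sided Gaussian bounds \cite{Ar}, and in particular $\Gamma(X,Y)\lesssim\|X-Y\|^{-n}$. It is the transition density of a continuous strong Markov process running backward in time. Parabolic measure $\omega^X$ is the distribution of the first point of $\Sigma$ reached from $X\in\Omega$. Its mass is at most one, and its definition requires no boundary regularity.

We use the following standard facts. For bounded Borel $f$, the function $u_f(X)=\int f\,d\omega^X$ is a weak solution. A bounded solution that is continuous on $\overline\Omega$ and vanishes for very negative times is of this form. The Green function
\[G(X,Y)=\Gamma(X,Y)-\int\Gamma(Z,Y)\,d\omega^X(Z)\ge0\]
is the transition density of the process killed at $\Sigma$, and it vanishes for a.e.\ $Y\notin\Omega$. Away from $X$, the function $G(X,\cdot)$ is a weak subsolution of the adjoint equation, with $L^*G(X,\cdot)=-\omega^X$.

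\subsection{Solvability and corona decompositions}
Let $Nu(Y)$ be the supremum of $|u(X)|$ over $X\in\Omega$ with $\|X-Y\|<2\delta(X)$. The $L^p$ Dirichlet problem is \emph{solvable} if $\|Nu_f\|_{L^p(\sigma)}\lesssim\|f\|_{L^p(\sigma)}$ for all $f\in C_c(\Sigma)$.

\begin{definition}\label{D:cor}
Parabolic measure has a \emph{corona decomposition} if there is $C_1$ with the following property. For each cube $Q_0$ with $\ell(Q_0)<r_0/C_1$, the family $\D(Q_0)$ is a disjoint union of trees whose tops have total measure at most $C_1\sigma(Q_0)$. For each tree $S$, with top $R$, there is $X_S\in\Omega$ with $\delta(X_S)\ge\ell(R)/C_1$ such that, for $Q\in S$ and $r\ge\ell(Q)$,
\[\sigma(R)\,\omega^{X_S}(Q)\ge\sigma(Q)/C_1,\qquad\sigma(R)\,\omega^{X_S}(B(Y_Q,r))\le C_1r^{n+1}.\]
\end{definition}

\section{Basic results and interior estimates}

\subsection{Parabolic measure and the Green function}

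\begin{lemma}\label{hit}
Let $Y\in\Sigma$, $r<r_0$ and $X\in\Omega$.
\begin{enumerate}
\item[(i)] If $|x-y|\le ar$ and $2r^2\le t-t_Y\le a^2r^2$, then $\omega^X(B(Y,C_ar))\ge c_a$.
\item[(ii)] If $\|X-Y\|\ge4r$, then $\omega^X(B(Y,r))\lesssim(r/\|X-Y\|)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The potential $g=\int_{B(Y,r)}\Gamma(\cdot,Z)\,d\sigma(Z)$ is continuous and satisfies $g\lesssim r$. For $\rho\ge2r$ we have $g\lesssim r(r/\rho)^n$ outside $B(Y,\rho)$. In case (i), $\int g\,d\omega^X=g(X)\ge c_ar$, and we take $\rho/r$ large. For (ii), use $G(X,Z)\ge0$ at $Z=(y,t_Y-2r^2)$.
\end{proof}

\begin{lemma}\label{green}
In Definition \ref{D:cor}, let $v=\sigma(R)G(X_S,\cdot)$ in $\Omega$ and $v=0$ elsewhere. If $Q\in S$ and $\ell(Q)\le c\,\ell(R)$, then $\sup_{B(Y_Q,3\ell(Q))}v\approx\ell(Q)$.
\end{lemma}

\begin{proof}
For the lower bound, test $L^*v=-\sigma(R)\omega^{X_S}$ with a bump function equal to one on $Q$ and apply Caccioppoli's inequality.

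For the upper bound put $Y=Y_Q$, $\rho=\ell(R)/(10C_1)$ and $M(r)=r^{-1}\sup_{B(Y,r)}v$, for $\ell(Q)\le r\le\rho$. Let $t_1=t_Y+2r^2$. If $r\approx\rho$, or if $X_S$ is not later than $t_1$, then $G\le\Gamma$ gives $M(r)\lesssim1$. Otherwise the semigroup property gives
\[M(r)\lesssim r^{-n-1}\int v(\xi,t_1)\,e^{-c|\xi-y|^2/r^2}d\xi.\]
By the Markov property and Lemma \ref{hit}(i), the region $|\xi-y|\le ar$ contributes at most $C_ar^{-n-1}\sigma(R)\omega^{X_S}(B(Y,C_ar))\le C_a$. The region $|\xi-y|\ge\rho/2$ contributes $O(1)$, because $\int v(\xi,t_1)d\xi\le\sigma(R)$. If $a$ is large, the rest contributes at most $\frac12\sup_{r\le r'\le\rho}M(r')$. Take the supremum in $r$ and absorb this term.
\end{proof}

\subsection{Smoothing}
Cover $\Omega$ by balls $W=B(X_W,\delta_W/100)$, $\delta_W=\delta(X_W)$, whose tenfold dilates have bounded overlap. Let $\chi_W$ be a subordinate smooth partition of unity with the usual derivative bounds. Let $A_W$ be the mean of $A$ on $3W$, and $e_W$ the $L^2$ mean oscillation of $A$ on $10W$. Put
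\[\bar A=(a_{ij})=\sum\chi_WA_W,\qquad e=\sum e_W1_W\lesssim\osc.\]
A \emph{normalized derivative} of order $i+2j$ is $\delta^{i+2j}\nabla^i\partial_t^j$. We write $|Df|=\delta|\nabla f|+\delta^2|f_t|$.

Suppose that $Lv=0$ and $0\le v\lesssim\delta$ on the balls $20W$ under consideration. Let $\Gamma_W$ be the fundamental solution for $A_W$, and set
\[v_W=v-\Gamma_W*\di\big(1_{3W}(A-A_W)\nabla v\big),\qquad V=\sum\chi_Wv_W.\]
Then $v_W$ solves the equation with matrix $A_W$ in $3W$. By Caccioppoli's inequality and the local integrability of $\nabla\Gamma_W$, the mean of $|v-v_W|$ on $3W$ is $O(\delta_We_W)$. Interior estimates for constant coefficients now show that, on $2W$, the functions $\bar A-A_W$ and $(V-v_W)/\delta_W$ and their normalized derivatives are $O(e_W)$.

Let $\alpha_W$ be the supremum on $W$ of the normalized derivatives of $V/\delta_W$ of orders $2$ through $6$, and let $\alpha=\sum\alpha_W1_W$. Interior estimates for $\nabla^2v_W$ give
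\begin{equation}\label{int}
\alpha_W^2\,\delta_W^{n+1}\lesssim\int_{2W}\delta|\nabla^2V|^2\,dX+e_W^2\,\delta_W^{n+1}.
\end{equation}
The residual $H=V_t-\di(\bar A\nabla V)$ equals $-(v-V)_t+\di((A-\bar A)\nabla v)+\di(\bar A\nabla(v-V))$. So for test functions $\Psi$,
\begin{equation}\label{res}
\Big|\int\Psi H\,dX\Big|\lesssim\sum_We_W\delta_W^{n+1}\sup_W\big(|D\Psi|+\delta^2|\nabla^2\Psi|\big).
\end{equation}

\subsection{Integration by parts}
Write $x=(x_0,x')$, $z=(x',t)$ and $p=\nabla V$. Suppose that on some open set
\begin{equation}\label{hod}
V\approx\delta,\qquad p_0\approx1,\qquad|p|+\alpha\lesssim1,
\end{equation}
and that $(s,z)=(V(X),z)$ are coordinates there, with inverse $x_0=\psi(s,z)$. Denote the coordinate derivatives by $\partial_s,\partial_j^z,\partial_t^z$, with $\partial_0^z=0$. Then
\[\partial_j=p_j\partial_s+\partial_j^z,\qquad\partial_t=V_t\partial_s+\partial_t^z,\qquad dX=\psi_s\,ds\,dz,\qquad V_t\psi_s=-\partial_t^z\psi.\]
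If $f$ or $g$ has compact support, integration by parts in $s$ and then in $z$ gives
\begin{align}
\int f\,\partial_j^zg\,ds\,dz&=\int s\,(\partial_j^zf\,\partial_sg-\partial_sf\,\partial_j^zg)\,ds\,dz,\label{n1}\\
\int sf\,\partial_t^zg\,ds\,dz&=\frac12\int s^2(\partial_t^zf\,\partial_sg-\partial_sf\,\partial_t^zg)\,ds\,dz.\label{n2}
\end{align}
Both are $O(\int|Df||Dg|\delta^{-1}dX)$. For compactly supported $f$, it follows from \eqref{n2} that
\begin{equation}\label{n3}
\int fV_t\,dX=\int s\,(\partial_sf\,\partial_t^z\psi+f\,\partial_t^z\psi_s)\,ds\,dz=O\Big(\int\alpha|Df|\frac{dX}\delta\Big).
\end{equation}

For a matrix $A$ and $p\ne0$ define
\[J(A,p)=\frac{Ap\cdot p}{|p|},\qquad P(A,p)=J(A,p)\frac p{|p|}.\]
Note that $p\cdot\nabla_pJ=J$, and that $\nabla_pP$ has determinant $(J/|p|)^n\approx1$. Without arguments, $J$ and $P$ are evaluated at $(\bar A,\nabla V)$. For a cutoff $\eta$ put
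\[\Lambda(\eta)=\nabla\eta\cdot\bar A\nabla V+\di(V\bar A\nabla\eta)+V\eta_t,\qquad[\eta]=\sum_W[\eta]_W1_W,\]
where $[\eta]_W$ is the supremum on $2W$ of the normalized derivatives of $\eta$ of orders $1$ through $3$.

\begin{lemma}\label{ito}
Let $0\le\eta\le1$ be a test function, and assume \eqref{hod} on the balls $2W$ that meet its support. Let $\Phi$ be smooth, $\phi(A,p)=\Phi(P(A,p))$ and $U=\phi(\bar A,\nabla V)$. Then
\begin{multline*}
\int\eta V\,a_{ij}\phi_{p_kp_l}V_{ik}V_{jl}\,dX=\int U\Lambda(\eta)\,dX+O\Big(\int\alpha|D(\eta U)|\frac{dX}\delta\Big)\\
+O_\Phi\Big(\int e\big(\eta(\alpha+e)+[\eta]\big)\frac{dX}\delta\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Differentiate $\di(\bar A\nabla V)=V_t-H$ and use the chain rule. Up to terms of size $O_\Phi(e(\alpha+e)\delta^{-2})$,
\[\di(\bar A^T\nabla U)-U_t=a_{ij}\phi_{p_kp_l}V_{ik}V_{jl}+T^{ij}_{kl}\partial_i\partial_ja_{kl}-\phi_{a_{kl}}\partial_ta_{kl}-\phi_p\cdot\nabla H,\]
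where $T^{ij}_{kl}=\phi_{a_{kl}}a_{ij}-\delta_{ik}\phi_{p_j}p_l$. Multiply by $\eta V$ and integrate. The left side becomes $\int U(\Lambda(\eta)+2\eta V_t-\eta H)$. We estimate the term with $V_t$ by \eqref{n3}, and both terms with $H$ by \eqref{res}. For the term with $\partial_ta_{kl}$ we use \eqref{n2}.

It remains to treat $T$. Since $P$ is homogeneous of degree one in $p$, and $(Ap\cdot p)\,\partial P/\partial a_{kl}=p_kp_lP$, we have $T^{ij}_{kl}p_ip_j=0$. Integrate by parts in $x_i$. Up to errors of the last type in the statement, we obtain
\[-\int\eta\,T^{ij}_{kl}p_i\,\partial_ja_{kl}\,dX=-\int\eta\,T^{ij}_{kl}p_i\,\partial^z_ja_{kl}\,dX.\]
By \eqref{n1} this is an error of the same type.
\end{proof}

\section{Proof of Theorem \ref{T2}}

The following construction replaces the use of boundary continuity.

\begin{lemma}\label{poles}
There are structural $c_0,c>0$ such that each cube $R$ with $\ell(R)<cr_0$ has a Borel subset $D_R$ and points $X_R,X_R'$ with
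\[\omega^{X_R}(D_R)\ge c_0,\qquad\omega^{X_R'}(D_R)\le c_0/4.\]
The segment joining these points lies in $\Omega\cap B(Y_R,\ell(R))\cap\{\delta\ge c\,\ell(R)\}$.
\end{lemma}

\begin{proof}
Scale so that $\ell(R)=1$. By \eqref{time} and the corkscrew condition, $B(Y_R,a_0/2)$ contains points $Y_1\in\Sigma$ and $X'\in\Omega$ such that $\delta(X')\ge c$ and $X'$ is later than $Y_1$ by at least $c$. Move along the segment from $X'$ to $Y_1$ until the first point $Z$ with $\delta(Z)=\rho$, where $\rho$ is small. Choose $Y\in\Sigma$ with $\|Z-Y\|=\rho$.

Along the segment, the spatial displacement is at most $C$ times the displacement in time. So there is a point $X$ between $X'$ and $Z$ with time $t_Z+4\rho^2$, and it satisfies $|x-y|\le2\rho$ and $3\rho^2\le t-t_Y\le5\rho^2$. By Lemma \ref{hit}, the set $D=\Sigma\cap B(Y,C\rho)$ satisfies $\omega^X(D)\ge c_0$ and $\omega^{X'}(D)\lesssim\rho^n$, with constants independent of $\rho$. Now fix $\rho$ small.
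\end{proof}

Fix $Q_0$. Call a subcube $Q$ of $R$ \emph{low} for $R$ if $\sigma(R)\omega^{X_R}(Q)\le\frac12c_0\sigma(Q)$. The subcubes of $R$ that lie in no low cube form a tree. Starting with $Q_0$, and restarting at the maximal low cubes, we partition $\D(Q_0)$ into trees. For each top $R$, let $F_R$ be $D_R$ with the low cubes for $R$ removed. The sets $F_R$ are pairwise disjoint, and $\omega^{X_R}(F_R)\ge c_0/2$. We claim that
\begin{equation}\label{pack}
\sum_R\sigma(R)\lesssim\sigma(Q_0).
\end{equation}

If the $L^p$ problem is solvable, then $|u_f(X_R)|^p\sigma(R)\lesssim\|f\|_p^p$. Hence $\sigma(F_R)\gtrsim\sigma(R)$, and \eqref{pack} follows.

Suppose instead that (a) holds. It extends to Borel data with $|f|\le1$. Indeed, we may approximate $f$ boundedly in $L^1(\sum2^{-i}\omega^{X_i})$, with $\{X_i\}$ dense in $\Omega$, and use the interior H\"older and Caccioppoli estimates. The solution $u_R$ with data $1_{F_R}$ satisfies $u_R(X_R)-u_R(X_R')\ge c_0/4$. Therefore
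\[\int_{\Omega\cap B(Y_R,2\ell(R))}|\nabla u_R|^2\delta\,dX\gtrsim\sigma(R).\]
Otherwise a rescaled sequence would converge uniformly, near a segment, to a nonconstant function with $\nabla u=0$ and, by the equation, $u_t=0$. Apply \eqref{cme} to finite sums $\sum\pm u_R$, whose data are bounded by one. Averaging over the signs gives \eqref{pack}.

Call a cube $Q$ in the tree with top $R$ \emph{high} if $\sigma(R)\omega^{X_R}(B(Y_Q,r))>C_1r^{n+1}$ for some $r\ge\ell(Q)$. By the Vitali lemma and \eqref{pack}, the high cubes of all the trees together cover a set of measure at most $C\sigma(Q_0)/C_1$. This is at most $\sigma(Q_0)/2$ if $C_1$ is large. Remove the high cubes and their subcubes from the trees, and repeat the whole construction in each maximal high cube. The resulting trees satisfy Definition \ref{D:cor}.\qed

\section{Proof of Theorem \ref{T3}}

Reverse time and transpose $A$, so that the functions $v$ of Lemma \ref{green} solve $Lv=0$ in $\Omega$ away from their poles. This affects neither \eqref{dkp} nor the conclusion. We use parameters $T$ (large), $\theta$ (small), $\eps\le\theta^2$ (small) and $K$ (large), chosen in this order. In the end all of them are structural.

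\subsection{Reduction to flat balls}
Fix $Q_0$, its corona decomposition and a small $\ell_*>0$. Let $\D_*$ consist of the subcubes of $Q_0$ of size at least $\ell_*$. Let $\mathcal N(Q)$ consist of the cubes that meet $B(Y_Q,K\ell(Q))$ and have size between $\ell(Q)/K$ and $K\ell(Q)$. Call $Q\in\D_*$ \emph{exceptional} if there is no tree $S$ with $\mathcal N(Q)\subset S\cap\D_*$. Put $m(Q)=\sigma(Q)$ for exceptional cubes, and otherwise
\[m(Q)=\int_{\Omega\cap B(Y_Q,K\ell(Q))\cap\{\delta\ge\ell(Q)/K\}}\osc^2\delta^{-1}dX.\]
Call $Q$ \emph{clean} if $m(Q)<\sigma(Q)/K$. Put $b(Q)=\beta(Y_Q,4\ell(Q))^2\sigma(Q)\lesssim\sigma(Q)$, and extend $b$ and $m$ to families of cubes by summation.

If $Q$ is exceptional, then either $\ell(Q)<K\ell_*$, or for some top $R$ the family $\mathcal N(Q)$ contains a cube in $\D(R)$ and a cube not in $\D(R)$. By the small boundary property, the cubes $Q$ associated in this way with a given $R$ have total measure at most $C_K\sigma(R)$. Together with \eqref{dkp}, this gives $m(\D_*)\le C_K\sigma(Q_0)$. We shall prove that
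\begin{equation}\label{goal}
\text{each $Q\in\D_*$ is the top of a tree $\T\subset\D_*$ with }b(\T)\lesssim m(\T).
\end{equation}
Partitioning $\D_*$ into such trees gives $b(\D_*)\lesssim\sigma(Q_0)$, and the theorem follows as $\ell_*\to0$. If $Q$ is not clean, take $\T=\{Q\}$.

From now on fix a tree $S$ and its function $v$. A ball $B$ of radius $r$ is \emph{in $S$} if it meets $\Sigma$ and all cubes meeting it with $r/2<\ell(Q)\le r$ belong to $S\cap\D_*$. It is \emph{clean} if, in addition, these cubes are clean.

\begin{definition}
A ball $B(Y,r)$ in $S$, with $Y\in\Sigma$, is \emph{flat} if for some $p\ne0$
\[|v(X)-p\cdot(x-y)|\le\eps r\quad\text{on }B(Y,r)\cap\{p\cdot(x-y)\ge0\},\]
and the point $X'=(y+rp/(2|p|),t_Y)$ lies in $\Omega$. Its \emph{slope} is $J(\bar A(X'),p)$.

A family $\T\subset\D_*$ is \emph{based on} a ball $B$ of radius $r$ if its cubes meet $B$ and have size at most $r$, and $\T$ contains all their ancestors of size at most $r$. The ball is \emph{$N$-good} if some family based on it satisfies $b(\T)\le Nr^{n+1}$ and $m(\T)\ge r^{n+1}/N$.
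\end{definition}

By Lemma \ref{green}, the slope of a clean flat ball is at most a structural constant $J^*$. The proof rests on two statements.

\begin{lemma}\label{start}
There is a structural $J_*>0$ such that the following holds for each $\eps$, if $K$ is large. For every clean $Q\in S$ there is a flat ball of slope at least $J_*$, contained in $B(Y_Q,a_0\ell(Q)/4)$, with radius at least $\ell(Q)/\sqrt K$.
\end{lemma}

\begin{proposition}\label{main}
The parameters can be chosen so that the following holds with a structural $C$. Let $B$ be a clean flat ball of radius $r$ and slope $J_0\ge J_*$. Then either $B$ is $C$-good, or there are flat balls $B_j\subset B$, with radii $r_j$ and slopes at least $J_0+\theta^2$, such that:
\begin{enumerate}
\item[(i)] the balls $3B_j$ are disjoint and $\sum r_j^{n+1}\ge r^{n+1}/C$;
\item[(ii)] the cubes $Q$ with $r_j<\ell(Q)\le r$ that meet $B_j$, for some $j$, lie in a family $\T_0$ based on $B$ with $b(\T_0)\le Cr^{n+1}$.
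\end{enumerate}
\end{proposition}

Assume these for the moment. A ball in $S$ that is not clean is $CK$-good, as a single cube shows. In the second alternative of Proposition \ref{main}, suppose that the $B_j$ are $N$-good. Their families are disjoint, and the union of these families with $\T_0$ shows that $B$ is $C'N$-good. By downward induction on the slope, in at most $J^*/\theta^2+1$ steps, all flat balls of slope at least $J_*$ are $N$-good with one structural $N$. For a clean $Q$, take the family belonging to the ball of Lemma \ref{start} and add the boundedly many missing ancestors in $\D(Q)$. This proves \eqref{goal}.

\subsection{Limits and touching points}
Consider a sequence of sets, operators and functions $v_j$ as above, with the same structural constants and with $K_j\to\infty$. Suppose each is scaled to have a clean cube of size about one near the origin. By Lemma \ref{green}, $v_j\lesssim\delta+K_j^{-1}$ on balls that exhaust $\R^{n+1}$. Along a subsequence, the boundaries converge locally in the Hausdorff distance to a set $\Sigma_\infty$, and $v_j\to v$ locally uniformly. We call $v$ a \emph{limit function}. It has the following properties.
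\begin{itemize}
\item Off $\Sigma_\infty$, the function $v\ge0$ is locally a solution with constant coefficients. On each component of $\{v>0\}$, the matrices $A_j$ converge in $L^2_{\rm loc}$ to a constant matrix, and $\bar A_j$, $V_j$ converge smoothly.
\item $v\lesssim\dist(\cdot,\Sigma_\infty)$, so $v$ is Lipschitz in the parabolic metric.
\item $\sup_{B(Y,r)}v\gtrsim r$ for $Y\in\Sigma_\infty$ and $r>0$.
\end{itemize}
The gradient of a smooth nonnegative function vanishes at its zeros. This gives a fact that we use several times.
\begin{equation}\label{hole}
\parbox{0.82\textwidth}{If limit functions converge to a nonzero linear function on a half-ball, then each interior point of its flat face is a limit of points of their sets $\Sigma_\infty$.}
\end{equation}

A zero $Z$ of $v$ is a \emph{touching point} if, for some $p\ne0$,
\[v(Z+X)\ge p\cdot x-o(\|X\|)\qquad\text{as }X\to0,\ t\le0.\]
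The points $Z+(\rho p,-\rho^2)$, for small $\rho>0$, lie in one component of $\{v>0\}$. If $A_0$ is the matrix of that component, we call $J(A_0,p)$ the \emph{slope} at $Z$.

\begin{lemma}\label{touch}
Let $Z$ be a touching point of slope $J$, and let $\eps>0$. In any neighborhood of $Z$, for all large $j$, the function $v_j$ has a flat ball of slope at least $J-\eps$, with radius independent of $j$.
\end{lemma}

\begin{proof}
Take $Z=0$ and $p=|p|e_0$. Let $v'$ be a blow-up limit of $v(\rho x,\rho^2t)/\rho$. It is Lipschitz and nonnegative, and $v'(0)=0$. In $\{x_0>0,t<0\}$ it satisfies $v'\ge p\cdot x$ and solves the equation with matrix $A_0$. Hence it dominates the Poisson integral of its values on $\{x_0=0\}$. Since $v'(\rho e_0,0)\lesssim\rho$, letting $\rho\to0$ gives
\[\int_{t<0}v'(0,x',t)\,|t|^{-1-n/2}e^{-C|x'|^2/|t|}\,dx'\,dt<\infty.\]
This integral is invariant under the blow-up scaling. So a blow-up limit $v''$ of $v'$ vanishes on $\{x_0=0,t\le0\}$. After a linear change of variables, odd reflection and Liouville's theorem give $v''=a\,p\cdot x$ on $\{x_0\ge0,t\le0\}$, with $a\ge1$.

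The function $v''$ is also a blow-up limit of $v$. By \eqref{hole}, for a suitable small $\rho$ and all large $j$, there is a boundary point $Y_j$ within $o(\rho)$ of $(0,-4\rho^2)$. The ball $B(Y_j,\rho)$ is flat, with vector $ap$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{start}]
By compactness and Lemma \ref{touch}, it suffices to find, for each limit function, a touching point in $B(Y_Q,a_0/8)$ with slope at least $2J_*$. Here $\ell(Q)=1$. By \eqref{time} and nondegeneracy, there are points $X_1$ and $Y_2\in\Sigma_\infty$ near $Y_Q$, and a structural $\rho$, such that $v\ge c$ on $B(X_1,2\rho)$ and $Y_2$ is later than $X_1$ by at least $c$.

Let $(\xi(t),t)$ be the segment from $X_1$ to $Y_2$. Follow the tube $|x-\xi(t)|\le\rho$ until the first time at which it contains a zero $Z$ of $v$. Up to that time $v$ solves a single equation in the tube, with some matrix $A_0$. Let $\varphi$ be the normalized principal Dirichlet eigenfunction of $\di(A_0\nabla\cdot)+\xi'\cdot\nabla$ in the ball of radius $\rho$. The maximum principle gives $v\ge c\varphi(x-\xi(t))$ in this part of the tube. So $Z$ lies on the side of the tube, and by Hopf's lemma it is a touching point with slope bounded below.
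\end{proof}

\subsection{Thin balls}
Fix $J_0\in[J_*,J^*]$ and put $P_0=J_0e_0$. For a ball $B=B(Y,r)$ put
\[Y^+=(y+re_0/2,\,t_Y+r^2/2),\qquad B^\tau=B(Y,r/2)\cap\{x_0-y_0>\tau r\}.\]
Call $B$ \emph{thin} if $Y^+\in\Omega$ and, with $l(X)=J_0(x_0-y_0)/a_{00}(Y^+)$,
\[v\ge l-M\theta r\ \text{ in }B,\qquad v(Y^+)\le l(Y^+)+M\theta r.\]
Say that $B$ \emph{gains} if there is a flat ball centered in $B$, with radius in $[r/\sqrt K,r]$ and slope at least $J_0+\theta^2$.

\begin{proposition}\label{thin}
There are structural $h,M,N_0,C$ with the following property. Let $0<\tau\le h/4$, let $\theta$ be small depending on $\tau$, let $\eps\le\theta^2$, and let $K$ be large. Suppose that $B=B(Y,r)$ is clean and thin and does not gain.
\begin{enumerate}
\item[(i)] Each point of $B(Y,r/2)$ with $x_0=y_0$ is within $\tau r$ of $\Sigma$. The set $B^\tau$ lies in $\Omega$, and on it $V\approx\delta\approx x_0-y_0$, $e\le\theta^2$ and
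\[|P-P_0|+\alpha\le C\theta\big(r/(x_0-y_0)\big)^{N_0}.\]
\item[(ii)] On $B^\tau$ we have $J-J_0\le\theta\big(\tau+C(x_0-y_0)/r\big)$.
\item[(iii)] If $|P-P_0|\le\theta$ on $B^{h/4}$, then there is a thin ball $B(Y+y'e_0,hr)$ in $S$ with $|y'|\le C\theta r$.
\end{enumerate}
\end{proposition}

We need a lemma for a constant coefficient operator $L_0$. Its proof is postponed to the end of the section. Write $B_\rho=B(0,\rho)$ and $B_\rho^+=B_\rho\cap\{x_0>0\}$.

\begin{lemma}\label{lin}
Let $\mu\in\R^n$ satisfy $\mu_0\approx|\mu|\approx1$. Let $w\ge-1$ be lower semicontinuous on $B_{2/3}\cap\{x_0\ge0\}$, with $L_0w=0$ and $w\le Cx_0^{-N_0}$ in $B_{2/3}^+$. Suppose that $\mu\cdot\nabla\varphi(Z)\le0$ whenever $\varphi$ is smooth, $L_0\varphi(Z)<0$, and $w-\varphi$ has a finite local minimum at a point $Z$ of $\{x_0=0\}$. Then $\mu\cdot\nabla w\le C'x_0$ in $B_{1/2}^+$, and each boundary value of $w$ is at least the lower limit of its interior values.
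\end{lemma}

\begin{proof}[Proof of Proposition \ref{thin}]
Take $B=B_1$. Letting $K\to\infty$, we see that it suffices to prove the conclusions, with room to spare, for limit functions $v$ in place of $V$. By Lemma \ref{touch}, these have no touching point in $B$ of slope greater than $J_0+2\theta^2$.

We argue by compactness again. Take such functions $v_j$ with $\theta_j\to0$. Each is positive in $B\cap\{x_0>CM\theta_j\}$ and solves an equation there with a constant matrix $A_j$. We may assume that $A_j\to A_0$ and that the numbers $J_0$ converge. Put
\[w_j=\frac{v_j-l_j}{M\theta_j}\ge-1.\]
Since $w_j(Y^+)\le1$, Harnack's inequality shows that a subsequence converges smoothly, on compact subsets of $B_{2/3}^+$, to a solution $w$ with $w\le Cx_0^{-N_0}$. Here $C$ does not depend on $M$. Together with \eqref{hole}, this proves (i), after an increase of $N_0$.

Extend $w$ by $w(Z)=\liminf_{j\to\infty,\,X\to Z}w_j(X)$. This is $+\infty$ for $x_0<0$, because $v_j\ge0$. We check the hypothesis of Lemma \ref{lin} with $\mu=\nabla_pJ(A_0,e_0)$. We may assume that the minimum of $w-\varphi$ at $Z$ is strict. Then, along a subsequence, functions $g_j=l_j+M\theta_j(\varphi+c_j)$ touch $v_j$ from below at points $Z_j\to Z$, in a fixed neighborhood of $Z$.

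Since $g_j$ increases in $x_0$, vertical segments on which $v_j>0$ join the points near $Z_j$ where $g_j>0$ to the region $x_0>CM\theta_j$. So the matrix at those points is $A_j$. If $v_j(Z_j)>0$, a strict subsolution would touch a solution from below, which is impossible. Hence $Z_j$ is a touching point, and
\[J\big(A_j,\nabla l_j+M\theta_j\nabla\varphi(Z_j)\big)\le J_0+2\theta_j^2.\]
As $J(A_j,\nabla l_j)=J_0$, we get $\mu\cdot\nabla\varphi(Z)\le0$. Lemma \ref{lin} now gives $\mu\cdot\nabla w\le C'x_0$, with $C'$ independent of $M$. Since $(J-J_0)/(M\theta_j)\to\mu\cdot\nabla w$, this proves (ii).

In case (iii) we have $|\nabla w|\le C/M$ on $B^{h/4}$. By the equation, $|w-w(he_0)|\le C_h/M$ on $B_{1/4}\cap\{x_0\ge h/3\}$. For $X\in B_{3h}^+$ we also have $w(X)\ge w(X+h\mu/\mu_0)-Ch^2$. Choose $h$ small and then $M$ large. We obtain $w\ge w(he_0)-h/4$ on $B_{3h}^+$, and hence on $B_{3h}$ by Lemma \ref{lin}. We also obtain $w\le w(he_0)+h/4$ near $(he_0/2,h^2/2)$.

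So, for large $j$, the ball of radius $h$ centered at the zero of $l_j+M\theta_jw(he_0)$ on the $x_0$-axis is thin, even with $M/2$ in place of $M$. It meets $\Sigma$ by (i), and it is in $S$ because $B$ is clean.
\end{proof}

\subsection{Proof of Proposition \ref{main}}
Scale and rotate so that $B=B_1$ and $p=|p|e_0$. Fix small structural constants $s_1$ and $\kappa$, and put $s_i=s_1^i$ and $\tau=e^{-3T}$.

\medskip\noindent\emph{Step 1. The stopping time.}
Let $\varrho_k=h^k/4$. For $\|z\|<s_1$, the ball $B_0(z)=B((0,z),\varrho_0)$ is thin and in $S$. Given a thin ball $B_k(z)$ of radius $\varrho_k$, we stop at the first of the following conditions that holds:
\begin{enumerate}
\item[(S1)] $B_k(z)$ is not clean;
\item[(S2)] $B_k(z)$ gains;
\item[(S3)] $|P-P_0|>\theta$ somewhere in $B_k(z)^{h/4}$.
\end{enumerate}
If none holds, Proposition \ref{thin}(iii) gives $B_{k+1}(z)$. Let $k(z)$ be the stopping index and $d_0(z)=\varrho_{k(z)}$. Balls of radius below $K\ell_*$ are not clean, so $d_0$ is bounded below.

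The sets $B_k(z)^\tau$ for which (S1) and (S2) fail overlap consecutively, and $\partial_0V\approx1$ on them. Descending a vertical line through these sets, let $\psi(s,z)$ be the first height at which $V=s$. By the implicit function theorem $\psi$ is smooth. We identify $(s,z)$ with the point $(\psi(s,z),z)$. If $\eps$ is small and $K$ is large, the flatness of $B$ gives
\begin{equation}\label{top}
|P-P_0|+\alpha\le\theta^2\qquad\text{where }s\ge\theta^2.
\end{equation}
So a stop with $d_0(z)\ge\theta$ has type (S1) or (S2). In that case one cube or one ball, with the boundedly many larger cubes that meet it, proves the proposition. We therefore assume that $d_0<\theta$ everywhere.

Let $d_1(z)=\sup_{z'}(d_0(z')-\kappa\|z-z'\|)$. Choose a smooth $d$ with $d_1\le d\le Cd_1$ and $|\nabla^i\partial_t^jd|\lesssim\kappa d^{1-i-2j}$ for $i+j\ge1$. Put
\[\OO_i=\{(s,z):\|z\|<s_i,\ e^{-2T}d(z)<s<s_i\},\qquad\E_i=\int_{\OO_i}e^2\frac{dX}\delta\lesssim1.\]
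Each point of $\OO_1$ lies in some $B_k(z)^\tau$ with $k<k(z)$ and $d(z)\le\varrho_k\approx\max(s,d(z))$. By Proposition \ref{thin}, on $\OO_1$ we have \eqref{hod}, $e\le\theta^2$, and
\begin{equation}\label{pt}
|P-P_0|+\alpha\lesssim\theta(1+d/s)^{N_0},\qquad J-J_0\lesssim\theta(e^{-T}+s/d).
\end{equation}

Call $z'$ \emph{dominant} if $d_1(z')\le2d_0(z')$. Given $z$, choose $z'$ with $d_0(z')-\kappa\|z-z'\|\ge d_1(z)/2$. Then $z'$ is dominant and $\|z-z'\|\le d_0(z')/\kappa$. By the Vitali lemma, there are dominant points $z_j$, with $\|z_j\|<s_3/2$, such that
\begin{equation}\label{vit}
\text{the balls }\{\|z-z_j\|\le d_0(z_j)/\kappa\}\text{ are disjoint, and }\sum d_0(z_j)^{n+1}\approx1.
\end{equation}

For $i=1,2$, let $\zeta_i(s,z)$ be a smooth cutoff. It equals one where $\max(s,\|z\|)\le\sqrt{s_is_{i+1}}$ and vanishes where this maximum exceeds $2\sqrt{s_is_{i+1}}$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $0<c\le1/2$ let $\xi_c=\chi(s/(cd)-1)$. Below, constants may depend on a fixed $c$. They depend on $T$ only where this is indicated.

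\medskip\noindent\emph{Step 2. A first square function bound.}
Apply Lemma \ref{ito} with $\eta=\zeta_i\xi_c$ and $U=|P-P_0|^2$. Since $\nabla_pP$ is invertible and $\theta$ is small, the left side is $\gtrsim\int\eta\delta|\nabla^2V|^2$. We have
\[U\lesssim\theta^2,\qquad|DU|\lesssim\theta(\alpha+e),\qquad|\Lambda(\eta)|\lesssim[\eta]/\delta,\qquad\int[\eta]\frac{dX}\delta\lesssim1.\]
With \eqref{int}, these show that $I=\int\eta\alpha^2\delta^{-1}dX$, which is finite, satisfies $I\lesssim\theta^2+\theta I+\E_i^{1/2}(1+I)^{1/2}$. Hence, for each fixed $c$,
\begin{equation}\label{crude}
\int_{s\ge cd}\zeta_i\,\alpha^2\frac{dX}\delta\lesssim\theta^2+\E_i^{1/2}.
\end{equation}

\medskip\noindent\emph{Step 3. The $\beta$-numbers.}
Let $\T$ consist of the cubes $Q$ that meet some ball $2B_k(z)$ with
\[\|z\|<s_2,\qquad k\le k(z),\qquad\varrho_k\ge d_1(z)/2,\qquad\varrho_k/2<\ell(Q)\le1.\]
This family is based on $B$, and $m(\T)\gtrsim\E_2$. We claim that $b(\T)\lesssim1$. We may discard the boundedly many cubes of size comparable to one.

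Let $\mathcal R=\OO_2\cap\{s\ge d\}$. For $Y\in\Sigma$, let $\rho(Y)$ be the infimum of $s$ over the points $X=(s,z)\in\mathcal R$ with $\|X-Y\|\le C_2s$. Here $C_2$ is a large structural constant, independent of $\kappa$. For $Q\in\T$ there is $X\in\mathcal R$ with $s\approx\ell(Q)$ and $B(Y_Q,4\ell(Q))\subset B(X,C_2s)$. So $\rho\lesssim\ell(Q)$ on this ball. Let $l_X(Y)=V(X)+\nabla V(X)\cdot(y-x)$.

Given $Y\in\Sigma\cap B(Y_Q,4\ell(Q))$, choose $X'=(s',z')\in\mathcal R$ with $s'\le\min(s,2\rho(Y))$ and $\|X'-Y\|\le C_2s'$. Then $|l_{X'}(Y)|\lesssim\rho(Y)$. Join $X$ to $X'$ by moving at level $s$ to $z'$ and then downward. Since $\kappa$ is small, this path stays above the level $d/2$. Differentiating $l_X(Y)$ along it gives
\[|l_X(Y)|\lesssim\rho(Y)+\sum_W\delta_W\alpha_W.\]
The sum is over the balls $W$ that meet $\OO_2\cap\{s\ge d/2\}$ and satisfy $\dist(Y,W)\lesssim\delta_W\lesssim\ell(Q)$. The zero set of $l_X$ is a hyperplane parallel to the time axis, and $|\nabla l_X|\approx1$. By the Cauchy--Schwarz inequality,
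\[b(Q)\lesssim\int_{B(Y_Q,4\ell(Q))}\Big(\frac{\rho(Y)^2}{\ell(Q)^2}+\sum_W\frac{\delta_W}{\ell(Q)}\alpha_W^2\Big)d\sigma(Y).\]
Summing the geometric series in $\ell(Q)$ gives $b(\T)\lesssim1+\sum\alpha_W^2\delta_W^{n+1}$, where $W$ meets $\OO_2\cap\{s\ge d/2\}$. The claim follows from \eqref{crude} with $i=1$.

Thus $B$ is good unless $\E_2$ is less than a threshold, which we may choose after $T$ and $\theta$. Assume that it is, and write $\zeta=\zeta_2$. From now on $o(1)$ denotes a quantity that can be made arbitrarily small, for fixed $T$, by taking $\theta$ small and then the threshold small. The last error term in Lemma \ref{ito} is then negligible. By \eqref{top} and \eqref{pt},
\begin{equation}\label{top2}
\int_{\OO_1}(|P-P_0|+\alpha)^2\,dX=o(1)\theta^2.
\end{equation}

\medskip\noindent\emph{Step 4. The flux oscillates little.}
Let $\mu=\nabla_pJ(\bar A,\nabla V)$ and $\gamma=\delta|\nabla^2V\mu|$. Apply Lemma \ref{ito} with
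\[U=e^{(J-J_0)/\theta}-1,\qquad\eta=\zeta\xi,\qquad\xi=\chi\big(1+T^{-1}\log(s/d)\big).\]
By \eqref{pt}, $|U|\lesssim1$ everywhere, and $U\lesssim e^{-T}+s/d$ where $s\le d$. By \eqref{pt} and \eqref{crude}, $\int\eta\alpha^2\delta^{-1}dX\le C_T\theta^2$. We have
\[\phi_{p_kp_l}=(1+U)\big(\theta^{-2}\mu_k\mu_l+O(\theta^{-1})\big).\]
So for large $T$ the left side in Lemma \ref{ito} is at least a constant times $\theta^{-2}\int_{s\ge cd}\zeta\gamma^2\delta^{-1}dX$, minus $C_T\theta$. The first error term is also $O(C_T\theta)$. The terms of $\Lambda(\eta)$ in which $\zeta$ is differentiated are bounded, so they contribute $O(\int|U|dX)=o(1)$, by \eqref{top}.

Finally, $\Lambda(\xi)$ is supported where $e^{-T}d\le s\le d$, and there
\[\Lambda(\xi)=\frac{\chi'}{Ts}\,\bar A\nabla V\cdot\nabla V+O\Big(\frac1{Td}+\frac1{T^2s}+\frac{C_T\theta}s\Big).\]
The first term is nonnegative, so the upper bound for $U$ may be used on it. Integrating in $s$ gives $\int\zeta U\Lambda(\xi)\,dX\le C/T+o(1)$. We conclude that
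\begin{equation}\label{gam}
\int_{s\ge cd}\zeta\gamma^2\frac{dX}\delta\lesssim\theta^2\big(T^{-1}+o(1)\big).
\end{equation}

\medskip\noindent\emph{Step 5. The square function is small.}
Let $\eta=\zeta\xi_c$, and expand the identity $\int\di(\eta V^2|\nabla^2V|^2\mu)\,dX=0$. Since $\mu\cdot\nabla V=J$,
\[2\int\eta VJ|\nabla^2V|^2+\int V^2|\nabla^2V|^2(\mu\cdot\nabla\eta+\eta\di\mu)=-2\int\eta V^2V_{ij}\mu_kV_{ijk}.\]
We have $\mu\cdot\nabla\xi_c\ge0$ because $\kappa$ is small, so that term may be dropped. On the right, write $\mu_kV_{ijk}=\partial_i(\mu_kV_{jk})-(\partial_i\mu_k)V_{jk}$ and integrate the first part by parts. Terms containing $\nabla\zeta$ are controlled by \eqref{top2}. Terms containing $\nabla\mu$ are $O(\theta^3)$, by \eqref{pt} and \eqref{crude}. Therefore
\[\int\eta\delta|\nabla^2V|^2dX\lesssim\int_{s\ge cd}\zeta\alpha\gamma\frac{dX}\delta+o(1)\theta^2.\]
Now use \eqref{crude}, \eqref{gam} and \eqref{int}. For each fixed $c$ we obtain
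\begin{equation}\label{fine}
\int_{s\ge cd}\zeta\alpha^2\frac{dX}\delta\lesssim\theta^2\big(T^{-1/2}+o(1)\big).
\end{equation}

\medskip\noindent\emph{Step 6. Stops of type \textup{(S3)} are rare.}
Apply Lemma \ref{ito} once more with $U=|P-P_0|^2$ and $\eta=\zeta\xi_c$, this time to estimate $\int U\Lambda(\eta)$. Its left side is bounded by \eqref{fine}. Moreover,
\[\Big|\int U\di(V\bar A\nabla\eta)\,dX\Big|\lesssim\theta\int(\alpha+e)|D\eta|\frac{dX}\delta\lesssim\theta^2\big(T^{-1/4}+o(1)\big).\]
Since $\kappa$ and $\theta$ are small, $\nabla\xi_c\cdot\bar A\nabla V+V\partial_t\xi_c\gtrsim\partial_s\xi_c\ge0$. Using \eqref{top2} for the terms with derivatives of $\zeta$, we get
\begin{equation}\label{exit}
\int\zeta\,|P-P_0|^2\,\partial_s\xi_c\,dX\lesssim\theta^2\big(T^{-1/4}+o(1)\big).
\end{equation}

Suppose $z_j$ has type (S3). For structural $c$ and $C$, the set
\[Z_j=\{\|z-z_j\|\le d_0(z_j),\ cd\le s\le Cd\}\]
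contains a point where $|P-P_0|>\theta$. The oscillation of $P$ on $Z_j$ is $\lesssim\sum(\alpha_W+e_W)$, summed over the boundedly many $W$ that meet $Z_j$. Thus
\[\theta^2d_0(z_j)^{n+1}\lesssim\int_{Z_j}|P-P_0|^2\partial_s\xi_c\,dX+\sum_{W\cap Z_j\ne\emptyset}(\alpha_W^2+e_W^2)\delta_W^{n+1}.\]
By \eqref{vit}, the sets involved are disjoint for different $j$. So \eqref{fine} and \eqref{exit} show that the points of type (S3) contribute at most $C(T^{-1/4}+o(1))$ to the sum in \eqref{vit}.

Fix $T$, then $\theta$ and the threshold, so that this is less than half of that sum. Then one of the other two types contributes at least a quarter of it. If it is (S1), the corresponding cubes that are not clean belong to $\T$. Then $m(\T)\gtrsim1/K$, and $B$ is good. If it is (S2), let $B_j$ be the flat balls supplied by the gains. They satisfy (i) by \eqref{vit}. To obtain (ii), add to $\T$ the cubes that meet $B_j$ and have size between $r_j$ and $d_0(z_j)$. This increases $b(\T)$ by at most $C_K\sum d_0(z_j)^{n+1}\le C_K$.\qed

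\subsection{Proof of Lemma \ref{lin}}
Let $D$ be a small half-cylinder in $B_{2/3}^+$, with flat side on $\{x_0=0\}$ and final time $t_2$. Let $\partial'D$ be the union of its bottom and its curved side. Consider the mixed problem
\[L_0\varphi=0\text{ in }D,\qquad\mu\cdot\nabla\varphi=0\text{ on the flat side},\qquad\varphi=g\text{ on }\partial'D.\]
Adding a constant antisymmetric matrix to the coefficients makes $\mu\cdot\nabla$ a multiple of the conormal derivative. Even reflection then gives a Dirichlet problem in a cylinder, with piecewise constant coefficients. So for continuous $g$ there is a continuous solution $\varphi(X)=\int g\,d\varpi^X$, smooth up to the flat side. The probability measure $\varpi^X$ does not charge the polar set $\partial'D\cap\{x_0=0\}$.

Suppose $g\le w$ on $\partial'D$. For $\epsilon>0$, the function $\varphi+\epsilon(x_0-(t_2-t)^{-1})$ is a strict subsolution with positive $\mu$-derivative on the flat side. By hypothesis, $w$ minus this function attains its minimum on $\partial'D$. Letting $\epsilon\to0$ and $g\uparrow w$ gives
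\begin{equation}\label{smv}
w(X)\ge\int w\,d\varpi^X
\end{equation}
for $X$ in $D$ or on its flat side. This proves the last assertion of the lemma.

Let $w^\epsilon$ be a mollification of $w$ in the variables $z$. By translation invariance it also satisfies \eqref{smv} for $X\in D$. All its $z$-derivatives are $O_\epsilon(x_0^{-N_0})$. Integrating the equation repeatedly in $x_0$ shows that $w^\epsilon$ is smooth up to $\{x_0=0\}$.

Suppose that $\mu\cdot\nabla w^\epsilon>0$ on the flat side of some $D$, and let $\varphi$ solve the mixed problem with data $w^\epsilon$. Then $w^\epsilon-\varphi$ is a nonnegative solution that vanishes on $\partial'D$ and cannot attain a maximum on the flat side. So it vanishes identically, which is a contradiction. Hence $\mu\cdot\nabla w^\epsilon\le0$ on $\{x_0=0\}$.

It follows that $(\mu\cdot\nabla w^\epsilon)_+$, extended by zero, is a subsolution in $B_{3/5}$. It is at most $Cx_0^{-N_0-1}$, uniformly in $\epsilon$, and so is bounded in $L^q$ for a small $q>0$. By Moser's estimate it is uniformly bounded in a smaller ball. A barrier then shows that it is at most $C'x_0$ in $B_{1/2}^+$. Let $\epsilon\to0$. This proves the lemma and completes the proof of Theorem \ref{T3}.\qed

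\section{Proof of Theorem \ref{T1}}

The implication (d)$\Rightarrow$(a) is trivial. By Theorems \ref{T2} and \ref{T3}, it remains to prove (c)$\Rightarrow$(d). We use two known results.

The first is the bilateral corona decomposition \cite[Theorem 3.3]{BHHLN1}. Given a small $\eps_0$, the cubes split into bad cubes and trees. The bad cubes and the tops contained in any cube $Q_0$ have total measure at most $C\sigma(Q_0)$. To each tree corresponds, after a rotation in space, a graph $x_0=\varphi(z)$ with $\mathrm{Lip}(1,1/2)$ constant at most $\eps_0$ and $\|D_t^{1/2}\varphi\|_{\rm BMO}\le C$. For each $Q$ in the tree, the points of $\Sigma$ in $B(Y_Q,\ell(Q)/\eps_0)$ lie within $\eps_0\ell(Q)$ of the graph, and conversely.

The second is \cite[Lemma 2.8]{HL}. Let $\varphi_s$ be the parabolic mollification of $\varphi$ at scale $s$. For $i+2j\ge2$, the functions $s^{i+2j-1}|\nabla^i_{s,x'}\partial_t^j\varphi_s|$ are bounded, and their squares are densities of Carleson measures with respect to $ds\,dz/s$.

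Let $|u|\le1$ be a solution, extended by zero outside $\Omega$. Extend the family of balls $W$ to cover $\R^{n+1}\setminus\Sigma$, with $e=0$ outside $\Omega$. The sets $U_Q=\{X:\delta(X)\ge\ell(Q),\ \dist(X,Q)\le2\ell(Q)\}$ cover $\Omega$, and Caccioppoli's inequality gives $\int_{U_Q}|\nabla u|^2\delta\lesssim\sigma(Q)$. This handles the bad cubes. So it suffices to take a finite tree $S$, with top $R$, contained in one of the trees above, and to bound the integral over $\bigcup_{Q\in S}U_Q$ by $C\sigma(R)$. By symmetry we consider only the part above the graph.

Put $\psi(s,z)=s+\varphi_s(z)$, and define $V$ by $V(\psi(s,z),z)=s$. Let $d$ be a smooth version of $\inf_{Q\in S}(\ell(Q)+\dist(z,\pi Q))$, where $\pi X=z$. Let $\eta$ be a standard cutoff that equals one where $cd\le s\le C\ell(R)$ and vanishes outside $cd/2\le s\le2C\ell(R)$. For suitable $c$, $C$ and then small $\eps_0$, we have $\eta=1$ on the upper parts of the sets $U_Q$, and \eqref{hod} holds near the support of $\eta$.

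Below, $W$ runs over the balls that meet this support. Those with $[\eta]_W\ne0$ satisfy $\sum\delta_W^{n+1}\lesssim\sigma(R)$. Put $\nu_W=\alpha_W+e_W+[\eta]_W$. By \eqref{dkp}, the Carleson bounds for $\varphi_s$ and Sobolev's inequality, $\sum\nu_W^2\delta_W^{n+1}\lesssim\sigma(R)$. Let $I=\int\eta\delta|\nabla u|^2dX$, and call a term \emph{harmless} if it is $O(\sigma(R)+\sigma(R)^{1/2}I^{1/2})$. By the Caccioppoli and Cauchy--Schwarz inequalities, the sums
\begin{equation}\label{harm}
\sum_W\nu_W\int_W\big(|\nabla u|+\delta|\nabla u|^2\big)dX,\qquad\sum_W\int_W|A-\bar A||\nabla u|\,dX
\end{equation}
are harmless.

Put $p=\nabla V$, $f=\eta p_0/(\bar Ap\cdot p)$ and $U=u^2$. Testing the equation $LU=-2A\nabla u\cdot\nabla u$ with $fV$ gives
\[I\approx2\int fVA\nabla u\cdot\nabla u\,dX=\int U(fV_t+Vf_t)\,dX-\int A\nabla U\cdot\nabla(fV)\,dX.\]
Up to harmless terms, the last integral is
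\[\int f\,\bar A\nabla U\cdot p\,dX=\int\eta\,\partial_sU\,ds\,dz+\int\eta\,q_j\,\partial_j^zU\,ds\,dz,\]
where the $q_j$ are smooth functions of $(\bar A,p)$. The first term on the right is $O(\sigma(R))$, and the second is harmless by \eqref{n1}.

To $\int UfV_t$ and $\int UVf_t$ apply the identities \eqref{n3} and \eqref{n2}; they extend to our $U$ by approximation. Every resulting term is harmless, except possibly for terms $\langle U_t,VF\rangle$ in which $F$ is a test function with $|F|+\delta|\nabla F|\lesssim\nu_W$ on each $W$. By the equation for $U$, such a term equals
\[-\int A\nabla U\cdot\nabla(VF)\,dX-2\int VF\,A\nabla u\cdot\nabla u\,dX,\]
and this is harmless by \eqref{harm}. Hence $I\lesssim\sigma(R)+\sigma(R)^{1/2}I^{1/2}$. Since $I$ is finite, $I\lesssim\sigma(R)$.\qed

\end{document}
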